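\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\FR}{\operatorname{FR}}
\newcommand{\LB}{\operatorname{LB}}
\newcommand{\hocolim}{\operatorname*{hocolim}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sym}{\mathfrak{S}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\noindent\textbf{Proof.}}{\hfill\rule{2mm}{2mm}\medskip}

\title{Cacti, rooted trees and the stable homology\\ of automorphism groups of free products}
\author{Claude}
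\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We identify the infinite loop space that carries the stable homology of the loop braid groups. We do the same for the groups $\Aut(G*\dots*G)$, where $G$ is any nontrivial finitely generated group with no infinite cyclic free factor. The answer is a free infinite loop space $Q(Y_+)$, where $Y$ is the unique homotopy type satisfying an analogue of Cayley's equation for rooted trees. For the loop braid groups, this equation is $Y\simeq Q(S^1\wedge Y_+)$.
\end{abstract}

\setcounter{section}{-1}

\section{Introduction}

The stable homology of several classical families of groups is the homology of an explicit iterated loop space. This holds for symmetric groups \cite{BP}, braid groups \cite{Se1}, mapping class groups of surfaces \cite{MW} and automorphism groups of free groups \cite{Ga}. Finding this loop space is the problem that follows a homological stability theorem; see the survey \cite{Wa}. We solve it here for the loop braid groups, and for the groups $\Aut(G^{*n})$ when $G$ is finitely generated and has no infinite cyclic free factor.

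Stability theorems for such families were proved by Hatcher and Wahl \cite{HW} and by Collinet, Djament and Griffin \cite{CDG}. The closest earlier work is that of Griffin \cite{Gr}. He built classifying spaces out of cacti, and split their homology as a sum, indexed by forests, of twisted homology groups of automorphism groups of forests. This describes the homology additively. It does not identify the plus construction, its homotopy groups or its infinite loop structure, and to our knowledge these have remained undetermined.

The main result is Theorem \ref{main}. Write $Q=\Omega^\infty\Sigma^\infty$. For $G$ freely indecomposable and not isomorphic to $\ZZ$, it gives an equivalence of infinite loop spaces
\begin{equation}
  \ZZ\times B\Aut(G^{*\infty})^+\simeq Q(Y_+),
  \qquad\text{where}\qquad
  Y\simeq Q(BG\wedge Y_+)_{h\Aut(G)} .
\end{equation}
The second relation determines $Y$. It is a homotopical form of the fact that a rooted tree consists of a root and a set of rooted trees. It follows that the homotopy groups of the plus construction are stable homotopy groups of $Y_+$, and one also obtains the stable homology of the commutator subgroups.

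The proof starts from Griffin's space. In each simplicial degree, cacti are freely generated by trees under disjoint union. The face maps do not respect these generators, because a branch can fall off a tree. After group completion, we replace each tree by the difference between the tree and its branches. This change of generators is unipotent, and the new generators are respected by the face maps.

Full automorphism groups in the presence of infinite cyclic factors contain transvections, and are not treated here.

\section{Symmetric automorphisms of free products}
\label{groups}

Fix a nonempty finite set $S$ of \textbf{colours}. For each $s\in S$, fix a nontrivial group $G_s$ and a group $A_s$ acting on $G_s$ by automorphisms. A \textbf{coloured set} is a finite set $I$ with a map to $S$. For $i\in I$ of colour $s$, we write $G_i$ and $A_i$ for copies of $G_s$ and $A_s$.

Let $G_I$ be the free product of the $G_i$ for $i\in I$. For $i\neq j$ and $g\in G_i$, the \textbf{partial conjugation} of $G_j$ by $g$ is the automorphism of $G_I$ that conjugates $G_j$ by $g$ and fixes the other factors. These automorphisms generate the \textbf{Fouxe-Rabinovitch group} $\FR_I$.

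Let $\cW$ be the groupoid of coloured sets in which a morphism $I\to I'$ is a pair $(\sigma,a)$, with $\sigma$ a colour-preserving bijection and $a\in\prod_{i\in I}A_i$. Morphisms compose as in a wreath product. Such a morphism induces isomorphisms $G_I\to G_{I'}$ and $\FR_I\to\FR_{I'}$. Let $W_I$ be the automorphism group of $I$ in $\cW$, and put
\begin{equation}
  \Gamma_I=\FR_I\rtimes W_I .
\end{equation}
These are the automorphism groups of the groupoid $\cG=\FR\rtimes\,\cW$, which is symmetric monoidal for the disjoint union of coloured sets. Choose a coloured set $J$ in which every colour occurs, and define the \textbf{stable group}
\begin{equation}
  \Gamma_\infty=\bigcup_{n\geq 1}\Gamma_{J^{\sqcup n}} .
\end{equation}

There are two main examples.

Let $G$ be a nontrivial finitely generated group with no infinite cyclic free factor. By Grushko's theorem, $G=G_J$, where the $G_s$ are freely indecomposable, pairwise non-isomorphic and different from $\ZZ$. Take $A_s=\Aut(G_s)$. Then $\Gamma_I=\Aut(G_I)$ for all $I$, by the theorem of Fouxe-Rabinovitch; see \cite{Gi} and \cite[Introduction and \S1.1]{Gr}. Hence $\Gamma_\infty$ is the union $\Aut(G^{*\infty})$ of the groups $\Aut(G^{*n})$.

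Take instead one colour, with $G_s=\ZZ$ and $A_s$ trivial. If $|I|=n$, then $\Gamma_I$ is the \textbf{loop braid group} $\LB_n$, the group of motions of $n$ oriented, unknotted and unlinked circles in $\mathbb{R}^3$. With $A_s=\{\pm1\}$ one gets the \textbf{extended loop braid group}, in which circles may be turned over. See \cite{BH}.

\section{Cacti}

\subsection{Cacti and labelled forests}

A \textbf{system of lobes} $X$ consists of a pointed $A_s$-set $(X_s,*)$ for each colour $s$. A morphism of systems is a family of equivariant pointed maps. As before, $X_i$ denotes $X_s$ when $i$ has colour $s$.

A \textbf{cactus} on a coloured set $I$ is a family $y=(y_{ij})_{i\neq j}$, with $y_{ij}\in X_i$, such that for distinct indices one has
\begin{gather}
  \label{c1} y_{ij}=*\quad\text{or}\quad y_{ji}=*,\\
  \label{c2} y_{jk}=*\quad\text{or}\quad y_{ij}=y_{ik}\quad\text{or}\quad y_{ji}=y_{jk}.
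\end{gather}
One may think of $y_{ij}$ as the point of the lobe $i$ that is closest to the lobe $j$. Let $C_I(X)$ be the set of cacti on $I$. We write $i<j$ when $y_{ij}\neq *$.

\begin{lemma}
\label{forest}
The relation $<$ is the ancestor relation of a rooted forest on $I$. This identifies cacti with rooted forests in which each edge from a vertex $i$ to one of its children is labelled by an element of $X_i\setminus\{*\}$.
\end{lemma}

\begin{proof}
Suppose that $i<j<k$. By (\ref{c1}), we have $i\neq k$ and $y_{ji}=*$. Then (\ref{c2}) gives $y_{ik}=y_{ij}$. So $<$ is a strict partial order, and $y$ is determined by its values on covering pairs. If $i<k$ and $j<k$ with $i\neq j$, then (\ref{c2}) shows that $i$ and $j$ are comparable. The order is therefore that of a rooted forest.

Conversely, take a labelled forest. If $k$ is a descendant of $i$, let $y_{ik}$ be the label of the first edge on the path from $i$ to $k$. Otherwise put $y_{ik}=*$. Condition (\ref{c1}) is clear. To check (\ref{c2}), assume $j<k$. If $j<i<k$, then $y_{ji}=y_{jk}$. If not, $i$ is an ancestor of both $j$ and $k$ or of neither, and $y_{ij}=y_{ik}$.
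\end{proof}

We may thus speak of the roots and of the trees of a cactus. Its \textbf{height} is the largest number of vertices in a chain.

Conditions (\ref{c1}) and (\ref{c2}) are disjunctions of equalities. They are preserved by restriction to a subset of $I$, an operation that we call \textbf{deleting} the other vertices. They are also preserved when a morphism $f:X\to X'$ is applied to all coordinates. The order of $f(y)$ is contained in the order of $y$. In particular, a root of $y$ is still a root of $f(y)$, although a tree of $y$ may break into several trees.

Let $\cC(X)$ be the groupoid of pairs $(I,y)$ with $y\in C_I(X)$. A morphism $(I,y)\to(I',y')$ is a morphism $(\sigma,a)$ of $\cW$ such that
\begin{equation}
  y'_{\sigma(i)\sigma(j)}=a_i\, y_{ij}.
\end{equation}
Disjoint union of forests makes $\cC(X)$ symmetric monoidal, functorially in $X$. If we set $I\sqcup I'=(I\times\{0\})\cup(I'\times\{1\})$, then deletions and morphisms of systems commute strictly with this sum. All the monoidal functors below are of this kind.

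\subsection{Classifying spaces}

Let $N_\bullet$ be the simplicial system of lobes formed by the nerves of the groups $G_s$. Thus $N_{s,q}=G_s^q$, pointed at $(1,\dots,1)$. The simplicial set $C_I(N_\bullet)$ has a single vertex.

For $I$ nonempty, its realization is Griffin's moduli space of cactus products of the spaces $BG_i$. Indeed, by \cite[\S2.2]{Gr}, that space is the subspace of $\prod_{i\neq j}BG_i$ formed by the coordinates $(y_{ij})$ of rooted trees on $I$ with arbitrary edge labels, the base point being allowed. Such coordinates satisfy (\ref{c1}) and (\ref{c2}). Conversely, a forest is obtained from a tree by joining one of its roots to the others with edges labelled $*$.

We use the following result, whose proof relies on the contractible complex of McCullough and Miller \cite{MM}.

\begin{theorem}[Griffin {\cite[Theorem A, \S2.3 and \S5]{Gr}}]
\label{griffin}
The space $|C_I(N_\bullet)|$ is aspherical, with fundamental group $\FR_I$. The loop in which only the coordinate $y_{ij}$ moves, along $g\in G_i$, corresponds to the partial conjugation of $G_j$ by $g$.
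\end{theorem}

\begin{corollary}
\label{model}
There is an equivalence of $E_\infty$-spaces $|B\cC(N_\bullet)|\simeq B\cG$.
\end{corollary}

\begin{proof}
The space $B\cC(N_q)$ is the homotopy colimit over $\cW$ of the sets $C_I(N_q)$. Hence the components of $|B\cC(N_\bullet)|$ are the homotopy orbit spaces $|C_I(N_\bullet)|_{hW_I}$, which are aspherical. The group $W_I$ fixes the unique vertex. The isomorphisms of Theorem \ref{griffin} commute with the morphisms of $\cW$ and with disjoint unions, as one sees on partial conjugations. So the fundamental groupoid of $|B\cC(N_\bullet)|$ is equivalent to $\cG$ as a symmetric monoidal groupoid. An $E_\infty$-space with aspherical components is equivalent to the classifying space of its fundamental groupoid.
\end{proof}

\section{Background on infinite loop spaces}

All colimits of spaces and spectra are homotopy colimits. An $E_\infty$-space $M$ has an associated connective spectrum $K(M)$, and the functor $K$ is left adjoint to $\Omega^\infty$. For a symmetric monoidal groupoid $\mathcal A$, we write $K\mathcal A$ for $K(B\mathcal A)$. We need the following standard facts; see \cite{Se2,GGN}.

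\begin{itemize}
\item[(K1)] The functor $K$ takes finite products to sums. It commutes with filtered colimits and geometric realizations, and these are computed on the underlying spaces.
\item[(K2)] If $\pi_0M$ is a group, then $M\to\Omega^\infty K(M)$ is an equivalence.
\item[(K3)] If $\mathcal A$ is the free symmetric monoidal groupoid on a groupoid $\mathcal B$, then the natural map $\Sigma^\infty B\mathcal B_+\to K\mathcal A$ is an equivalence. This is the Barratt--Priddy--Quillen--Segal theorem.
\end{itemize}

We also use the group completion theorem \cite{MS,RW}. Every object of $\cG$ is a summand of some $J^{\sqcup n}$, so it takes the following form.

\begin{itemize}
\item[(K4)] The natural map from $B\Gamma_\infty$ to the base point component $\Omega_0^\infty K\cG$ induces an isomorphism in homology for every local system on the target. In particular, $\Omega_0^\infty K\cG$ is the plus construction $B\Gamma_\infty^+$.
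\end{itemize}

The problem is therefore to compute the spectrum $K\cG$. By Corollary \ref{model} and (K1), we have
\begin{equation}
  \label{realization}
  K\cG\simeq|K\cC(N_\bullet)| .
\end{equation}

\section{Forests and rooted trees}

\subsection{Marked cacti}

A \textbf{marked cactus} is a triple $(I,y,m)$, where $(I,y)$ is a cactus and $m$ is a subset of its roots. Marked cacti, with the morphisms that preserve the marked subset, form a symmetric monoidal groupoid $\cD(X)$. Since roots remain roots, a morphism $f:X\to X'$ induces a functor
\begin{equation}
  \cD(f)(I,y,m)=(I,f(y),m).
\end{equation}

There are two symmetric monoidal functors
\begin{equation}
  \alpha,\beta:\cD(X)\to\cC(X).
\end{equation}
The functor $\alpha$ forgets the marking. The functor $\beta$ deletes the vertices of $m$, so that their children become roots. Both are natural in $X$.

Let $\cF(X)$ be the full subgroupoid of $\cD(X)$ in which all roots are marked. Define a third symmetric monoidal functor
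\begin{equation}
  \gamma:\cD(X)\to\cF(X)
\end{equation}
by deleting all trees whose root is not marked. The functor $\cD(f)$ need not preserve $\cF$, so we put
\begin{equation}
  \cF(f)=\gamma\circ\cD(f).
\end{equation}
We have
\begin{equation}
  \gamma\circ\cD(f)\circ\gamma=\gamma\circ\cD(f),
\end{equation}
because both sides send $(I,y,m)$ to the restriction of $f(y)$ to the set
\begin{equation}
  m\cup\{\,j\notin m : f(y_{ij})\neq *\text{ for some }i\in m\,\}.
\end{equation}
It follows that $\cF$ is a functor of $X$ and that $\gamma$ is natural.

Let $\cT(X)\subset\cF(X)$ be the full subgroupoid of \textbf{trees}, defined by $|m|=1$. This is a subfunctor of $\cF$. Every forest is uniquely a disjoint union of trees, so $\cF(X)$ is the free symmetric monoidal groupoid on $\cT(X)$. By (K3), there is an equivalence, natural in $X$,
\begin{equation}
  \label{free}
  \Sigma^\infty B\cT(X)_+\simeq K\cF(X).
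\end{equation}

\textbf{Remark.} For a fixed $X$, the groupoids $\cC(X)$ and $\cF(X)$ are the same. They differ as functors of $X$. When the label of an edge at a root becomes $*$, the corresponding branch is kept in $\cC$ and discarded in $\cF$.

\subsection{Comparison}

This difference disappears after group completion.

\begin{proposition}
\label{comparison}
There is an equivalence of spectra, natural in the system $X$,
\begin{equation}
  K\cC(X)\simeq\Sigma^\infty B\cT(X)_+ .
\end{equation}
\end{proposition}

\begin{proof}
Let $P(X)$ be the homotopy fibre of $\beta:K\cD(X)\to K\cC(X)$. We have natural maps
\begin{equation}
  \label{zigzag}
  K\cC(X)\xleftarrow{\ \alpha\ }P(X)\xrightarrow{\ \gamma\ }K\cF(X).
\end{equation}
By (\ref{free}), it is enough to show that both are equivalences. This can be checked for one $X$ at a time, so we may now use identifications that are not natural.

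Identify $\cF(X)$ with $\cC(X)$, and put $E=\pi_*K\cC(X)$. Separating the unmarked trees from the marked trees gives a symmetric monoidal equivalence
\begin{equation}
  \cD(X)\simeq\cC(X)\times\cC(X).
\end{equation}
Hence $\pi_*K\cD(X)=E\oplus E$. Let $b:E\to E$ be induced by the symmetric monoidal endofunctor of $\cC(X)$ that deletes all roots. On homotopy groups, our three functors are given by
\begin{equation}
  \alpha(u,v)=u+v,\qquad \beta(u,v)=u+bv,\qquad \gamma(u,v)=v.
\end{equation}
Since $\beta$ is surjective, $\pi_*P(X)$ is its kernel, which is the set of pairs $(-bv,v)$. On this kernel,
\begin{equation}
  \gamma(-bv,v)=v,\qquad \alpha(-bv,v)=(1-b)v .
\end{equation}
So $\gamma$ is an equivalence in (\ref{zigzag}), and it remains to invert $1-b$.

Cacti of height at most $h$ form a symmetric monoidal subgroupoid $\cC^{h}(X)$, and $\cC(X)$ is the increasing union of these. By (K1), every $v\in E$ comes from $\pi_*K\cC^h(X)$ for some $h$. Deleting all roots $h$ times sends every object of $\cC^h(X)$ to the empty cactus, so $b^hv=0$. Thus $b$ is locally nilpotent, and $1+b+b^2+\cdots$ is an inverse of $1-b$.
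\end{proof}

We now introduce the \textbf{space of trees}
\begin{equation}
  Y=|B\cT(N_\bullet)| .
\end{equation}
The functor $\Sigma^\infty(-)_+$ commutes with realizations. So (\ref{realization}) and Proposition \ref{comparison} give
\begin{equation}
  \label{suspension}
  K\cG\simeq\Sigma^\infty Y_+ .
\end{equation}

\section{Computation of the space of trees}

\subsection{A functional equation}

For a space $T$, put
\begin{equation}
  \label{phi}
  \Phi(T)=\coprod_{s\in S}Q(BG_s\wedge T_+)_{hA_s}.
\end{equation}
Here $A_s$ acts on the pointed space $BG_s$ only, and the homotopy orbits are the ordinary, unpointed Borel construction. For instance, $\Phi(\emptyset)=\coprod_sBA_s$.

\begin{lemma}
\label{unique}
If $T\simeq\Phi(T)$, then $T$ is equivalent to the homotopy colimit of
\begin{equation}
  \emptyset\longrightarrow\Phi(\emptyset)\longrightarrow\Phi^2(\emptyset)\longrightarrow\cdots,
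\end{equation}
where each map is obtained by applying $\Phi$ to the previous one. Moreover, the map $\Phi^h(\emptyset)\to T$ is $(h-1)$-connected.
\end{lemma}

\begin{proof}
Let $f$ be an $r$-connected map of spaces, with the convention that every map is $(-1)$-connected. The cofibre of $\Sigma^\infty f_+$ has its homotopy groups in degrees at least $r+1$. After smashing with the connected pointed space $BG_s$, they lie in degrees at least $r+2$. So $Q(BG_s\wedge f_+)$ is $(r+1)$-connected, and so is $\Phi(f)$.

Choose an equivalence $e:\Phi(T)\to T$. Starting from $f_0:\emptyset\to T$, define $f_{h+1}=e\circ\Phi(f_h)$. By induction, these maps are compatible up to homotopy with the maps of the sequence, and $f_h$ is $(h-1)$-connected. They induce an equivalence from the homotopy colimit to $T$.
\end{proof}

\subsection{Removing the root}

Let $Z$ be a pointed set and $X$ a system of lobes. Let $\cL(Z,X)$ be the symmetric monoidal groupoid of triples $(I,y,z)$, where $(I,y)$ is a cactus and $z:I\to Z\setminus\{*\}$ is constant on each tree. Its morphisms are the morphisms of cacti that preserve $z$.

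A morphism of systems acts on $y$ and leaves $z$ unchanged. This is allowed because it only subdivides trees. A pointed map $Z\to Z'$ acts by composition with $z$, followed by the deletion of the vertices whose value has become $*$. These two operations commute, and make $\cL$ a functor of the pair $(Z,X)$.

\begin{lemma}
\label{smash}
There is an equivalence $Z\wedge K\cC(X)\simeq K\cL(Z,X)$, natural in $(Z,X)$.
\end{lemma}

\begin{proof}
The functor $Z\mapsto K\cL(Z,X)$ sends a point to the zero spectrum and $S^0$ to $K\cC(X)$. It therefore has a natural assembly map
\begin{equation}
  Z\wedge K\cC(X)\to K\cL(Z,X),
\end{equation}
whose components are induced by the pointed maps $S^0\to Z$. If $Z$ is finite, sorting the trees by the value of $z$ identifies $\cL(Z,X)$ with a product of copies of $\cC(X)$ indexed by $Z\setminus\{*\}$. The assembly map is then an equivalence by (K1). The general case follows by taking the filtered colimit over finite pointed subsets of $Z$.
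\end{proof}

\begin{proposition}
\label{equation}
The space of trees satisfies $Y\simeq\Phi(Y)$.
\end{proposition}

\begin{proof}
Take a tree $(I,y)$ whose root $r$ has colour $s$. Delete $r$, and record the function $z(j)=y_{rj}$. By Lemma \ref{forest}, the result is an object of $\cL(X_s,X)$, and the tree can be rebuilt from it. A morphism of trees has one further component $a_r\in A_s$, which acts on the values of $z$. We obtain an equivalence of groupoids
\begin{equation}
  \label{root}
  \cT(X)\longrightarrow\coprod_{s\in S}\cL(X_s,X)/\!\!/A_s ,
\end{equation}
where $/\!\!/$ denotes the action groupoid and $A_s$ acts through the first variable of $\cL$ only. This functor is natural in $X$. Indeed, on both sides a morphism $f$ is applied to all coordinates, and the vertices $j$ with $f(y_{rj})=*$ are deleted.

Consider the $E_\infty$-space with $A_s$-action
\begin{equation}
  M_s=\big|\,[q]\mapsto B\cL(N_{s,q},N_q)\,\big| .
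\end{equation}
Homotopy orbits commute with realizations, so (\ref{root}) gives
\begin{equation}
  \label{orbits}
  Y\simeq\coprod_{s\in S}(M_s)_{hA_s}.
\end{equation}

A bisimplicial object has the same realization as its diagonal. By (K1), Lemma \ref{smash} and (\ref{realization}), it follows that
\begin{equation}
  K(M_s)\simeq\big|\,[q]\mapsto N_{s,q}\wedge K\cC(N_q)\,\big|\simeq BG_s\wedge K\cG .
\end{equation}
By naturality in $Z$, these equivalences are $A_s$-equivariant, with trivial action on $K\cG$.

The set $N_{s,0}$ is a point, so the only object of $\cL(N_{s,0},N_0)$ is the empty cactus. Hence $M_s$ is connected. By (K2) and (\ref{suspension}), we get equivariant equivalences
\begin{equation}
  M_s\simeq\Omega^\infty(BG_s\wedge K\cG)\simeq Q(BG_s\wedge Y_+).
\end{equation}
Substituting in (\ref{orbits}) gives $Y\simeq\Phi(Y)$.
\end{proof}

Combining (\ref{suspension}), Lemma \ref{unique}, Proposition \ref{equation} and (K4), we have proved the main result.

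\begin{theorem}
\label{main}
Up to homotopy equivalence, there is a unique space $Y$ such that
\begin{equation}
  Y\simeq\coprod_{s\in S}Q(BG_s\wedge Y_+)_{hA_s},
\end{equation}
namely $Y=\hocolim_h\Phi^h(\emptyset)$. The spectrum $K\cG$ is the suspension spectrum $\Sigma^\infty Y_+$. Consequently
\begin{equation}
  B\Gamma_\infty^+\simeq Q_0(Y_+)
  \qquad\text{and}\qquad
  H_*(\Gamma_\infty;\ZZ)\cong H_*(Q_0(Y_+);\ZZ),
\end{equation}
where $Q_0$ denotes the base point component.
\end{theorem}

\section{Stable homology}

\subsection{Automorphisms of free products}

The first example of Section \ref{groups} gives the following statement.

\begin{corollary}
Let $G$ be a nontrivial finitely generated group with no infinite cyclic free factor. Let $G_1,\dots,G_r$ represent the isomorphism classes of its freely indecomposable factors. Then $B\Aut(G^{*\infty})^+\simeq Q_0(Y_+)$, where $Y$ is the unique solution of
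\begin{equation}
  Y\simeq\coprod_{s=1}^{r}Q(BG_s\wedge Y_+)_{h\Aut(G_s)} .
\end{equation}
\end{corollary}

For the universal Coxeter groups $(\ZZ/2)^{*n}$, the equation is
\begin{equation}
  \label{coxeter}
  Y\simeq Q(\mathbb{R}P^\infty\wedge Y_+).
\end{equation}

Since Theorem \ref{main} gives a homotopy type, it also determines invariants that the homology groups of $\Gamma_\infty$ do not.

\begin{corollary}
\label{commutator}
In the setting of Theorem \ref{main}, one has $\pi_d(B\Gamma_\infty^+)=\pi_d^s(Y_+)$ for $d\geq1$. The commutator subgroup of $\Gamma_\infty$ has the integral homology of the universal cover of $Q_0(Y_+)$.
\end{corollary}

\begin{proof}
The first statement follows from the theorem. The fundamental group of $Q_0(Y_+)$ is abelian, so it is $H_1(\Gamma_\infty)$. For the second statement, apply (K4) to the local system $\ZZ[H_1(\Gamma_\infty)]$ and use Shapiro's lemma.
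\end{proof}

\subsection{Loop braid groups}

\begin{corollary}
\label{loop}
One has $\ZZ\times B\LB_\infty^+\simeq Q(Y_+)\simeq\Omega Y$, where $Y$ is the unique solution of
\begin{equation}
  \label{lambert}
  Y\simeq Q(S^1\wedge Y_+).
\end{equation}
For the extended loop braid groups, the plus construction is $Q_0(Y_+)$ with
\begin{equation}
  Y\simeq Q(S^1\wedge Y_+)_{h\{\pm1\}},
\end{equation}
where $-1$ acts on $S^1$ by a reflection fixing the base point.
\end{corollary}

\begin{proof}
Apply the theorem with $G_s=\ZZ$. The equivalence $Q(Y_+)\simeq\Omega Y$ is obtained by looping (\ref{lambert}).
\end{proof}

\textbf{Remark.} In the extended case, $\Phi(\emptyset)=\mathbb{R}P^\infty$ is rationally acyclic. If $T$ is rationally acyclic, then $Q(S^1\wedge T_+)$ is rationally a circle on which $-1$ has degree $-1$, so $\Phi(T)$ is rationally acyclic too. This agrees with the known rational acyclicity of the extended groups \cite{Gr,Wi}.

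\medskip

Equation (\ref{lambert}) can also be used to compute homotopy groups one after the other. Here are the first two.

\begin{proposition}
One has
\begin{equation}
  \pi_1(B\LB_\infty^+)=\ZZ\oplus\ZZ/2,\qquad
  \pi_2(B\LB_\infty^+)=\ZZ\oplus(\ZZ/2)^3 .
\end{equation}
The second group is the Schur multiplier of the commutator subgroup of $\LB_\infty$.
\end{proposition}

\begin{proof}
By (\ref{lambert}), the space $Y$ is a connected loop space and $\pi_{d+1}(Y)=\pi_d^s(Y_+)$. In particular $\pi_1(Y)=\ZZ$. Let $\widetilde Y$ be the universal cover. Multiplying a generator of $\pi_1(Y)$ with the covering map gives an equivalence $S^1\times\widetilde Y\simeq Y$. Therefore
\begin{equation}
  \pi_d^s(Y_+)=\pi_d^s(\widetilde Y_+)\oplus\pi_{d-1}^s(\widetilde Y_+).
\end{equation}
The first and second stable stems are both $\ZZ/2$, and $\widetilde Y$ is simply connected. For $d=1$ we get $\ZZ/2\oplus\ZZ$, which is also $\pi_2(\widetilde Y)$. For $d=2$ we get $\ZZ/2\oplus\pi_2(\widetilde Y)\oplus\ZZ/2$. The last statement follows from Corollary \ref{commutator} and the Hurewicz theorem.
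\end{proof}

\section{Appendix}

We record the recursions for Betti numbers that follow from (\ref{coxeter}) and (\ref{lambert}). These numbers can also be extracted from the sum over forests in \cite{Gr}. In both cases $Y$ is connected, so that $Q_0(Y_+)\simeq Q_0S^0\times QY$. The descriptions of the homology of $Q$ used below are classical; see \cite{CLM}.

\subsection{Rational coefficients}

For a connected pointed space $T$, the rational homology of $QT$ is the free graded-commutative algebra on $\widetilde H_*(T;\QQ)$. Let $Y$ be the solution of (\ref{lambert}) and put $y_d=\dim H_d(Y;\QQ)$. Then
\begin{equation}
  \sum_{d\geq0}y_d\,t^d=\prod_{d\text{ odd}}(1+t^d)^{y_{d-1}}\prod_{d\geq2\text{ even}}(1-t^d)^{-y_{d-1}} .
\end{equation}
For $d\geq1$, the number $y_d$ is the rank of $\pi_d(B\LB_\infty^+)$. The ring $H^*(\LB_\infty;\QQ)$ is free graded-commutative, with $y_d$ generators in each degree $d\geq1$.
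\begin{equation}
\begin{array}{c|cccccccc}
d&0&1&2&3&4&5&6&7\\ \hline
y_d&1&1&1&2&4&8&16&34\\
\dim H_d(\LB_\infty;\QQ)&1&1&1&3&7&15&32&74
\end{array}
\end{equation}

\subsection{Coefficients modulo $2$}

For a connected pointed space $T$, the algebra $H_*(QT;\FF_2)$ is polynomial on the classes
\begin{equation}
  Q_{i_1}\cdots Q_{i_r}x,\qquad r\geq0,\quad 1\leq i_1\leq\dots\leq i_r .
\end{equation}
Here $x$ runs over a basis of $\widetilde H_*(T;\FF_2)$, and the operation $Q_i$ sends degree $d$ to degree $2d+i$. The Poincar\'e series of $Q_0S^0$ is obtained in the same way from one class $x$ of degree $0$, with $r\geq1$. Applying this degree by degree to (\ref{lambert}) and (\ref{coxeter}) gives the following values.
\begin{equation}
\begin{array}{c|ccccc}
d&0&1&2&3&4\\ \hline
\dim H_d(\LB_\infty;\FF_2)&1&2&6&18&50\\
\dim H_d(\Aut((\ZZ/2)^{*\infty});\FF_2)&1&2&7&24&80
\end{array}
\end{equation}

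\end{document}
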